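\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\h}{{\mathrm h}}
\newcommand{\p}{{\mathrm p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\bar u}
\newcommand{\D}{\mathsf D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cof}{cof}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\title{Controllability of the compressible Navier--Stokes equations,\\ uniformly in the Mach number}
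\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The exact controllability of viscous compressible flows has been studied at a fixed Mach number $\eps$. We ask whether it survives the incompressible limit $\eps\to0$.

We consider the barotropic Navier--Stokes equations on the torus, with a force supported in an open set $\omega$ and no control on the mass equation. The target is a uniform flow, and $T^*$ is the time this flow needs to carry every point into $\omega$.

We prove that, in any time $T>T^*$, all the data in a ball of radius independent of $\eps$ are steered exactly to the target by forces bounded independently of $\eps$. This fails for $T<T^*$. In dimensions two and three, smooth data of any size are allowed when $\eps$ is small. The data may be ill prepared, and subsequences of the controls converge to controls of the incompressible equations.

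The proof splits the linearized spectrum into a hyperbolic and a parabolic part, at a frequency of order $\eps^{-4/3}$. Finite differences of high order in time separate the two parts with an explicit cost, which the dissipation then absorbs.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Slightly compressible flows with a localized force}

The control system under study is
\begin{equation}\label{NS}\tag{NS$_\eps$}
\left\{\begin{array}{ll}
\partial_t\rho+\dv(\rho u)=0&\text{in }(0,T)\times\T^d,\\
\rho(\partial_tu+u\cdot\nabla u)-\LL u+\eps^{-2}\nabla p(\rho)=f&\text{in }(0,T)\times\T^d,\\
(\rho,u)(0)=(\rho_0,u_0)&\text{in }\T^d,
\end{array}\right.
\end{equation}
where
\begin{itemize}
\item $\T^d=(\R/2\pi\Z)^d$, $d\ge2$, $\LL=\mu\Delta+(\lambda+\mu)\nabla\dv$, and $\eps\in(0,1]$ is the Mach number,
\item the state consists of the density $\rho$ and the velocity $u$,
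\item the control is the force $f$, supported in a nonempty open set $\omega\subset\T^d$.
\end{itemize}
Throughout, we fix an integer $s$ and suppose that
\begin{gather}
\mu>0,\qquad \nu:=\lambda+2\mu>0,\tag{H.1}\\
p\text{ is smooth near }1,\qquad p'(1)=1,\tag{H.2}\\
s>d/2+1.\tag{H.3}
\end{gather}
The target is the constant solution $(1,\ub)$, with $\ub\in\R^d$. Mass is conserved, so we always assume $\int(\rho_0-1)=0$. We write $\|\cdot\|_k$ for the norm of $H^k(\T^d)$ and measure the distance to the target by
\[
|\rho,u|_{k,\eps}=\eps^{-1}\|\rho-1\|_k+\|u-\ub\|_k .
\]
This is the scaling of ill-prepared data: it allows acoustic waves of amplitude one, with time frequencies of order $1/\eps$. A \emph{trajectory} is a solution of \eqref{NS} with $(\rho,u)\in C^0([0,T];H^s)$, $u\in L^2(0,T;H^{s+1})$ and $f\in L^2(0,T;H^{s-1})$. Its \emph{size} is
\[
\sup_{0\le t\le T}|\rho(t),u(t)|_{s,\eps}+\|f\|_{L^2(0,T;H^{s-1})}.
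\]

\begin{definition}\label{def}
The family \eqref{NS} is \emph{uniformly locally controllable in time $T$} if there are $\delta,C>0$ and a compact set $K\subset\omega$ with the following property. For every $\eps\in(0,1]$ and all data with $\eta:=|\rho_0,u_0|_{s+2,\eps}\le\delta$, there is a trajectory of size at most $C\eta$ such that $\supp f\subset[0,T]\times K$ and $(\rho,u)(T)=(1,\ub)$.
\end{definition}

We address three questions.
\begin{itemize}
\item Does this property hold, and from which time on?
\item Do the controls converge to controls of the incompressible equations?
\item Can the smallness of the data be traded for the smallness of $\eps$?
\end{itemize}

\subsection{Statement of the results}

\subsubsection{Small data, minimal time}

\begin{theorem}\label{th:main}
Define, with the convention $\inf\emptyset=+\infty$,
\[
T^*=\inf\{T>0;\ \forall x\in\T^d,\ \exists t\in(0,T),\ x+t\ub\in\omega\}.
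\]
Then the family \eqref{NS}
\begin{enumerate}
\item[(i)] is not uniformly locally controllable in any time $T<T^*$,
\item[(ii)] is uniformly locally controllable in every time $T>T^*$.
\end{enumerate}
\end{theorem}

If the coordinates of $\ub$ are rationally independent, then $T^*$ is finite for every $\omega$, however small. The obstruction (i) is already present for each fixed $\eps$. Uniformity therefore costs no additional time.

Let $\PP$ be the Leray projection onto divergence-free fields.

\begin{corollary}\label{cor:limit}
Consider trajectories $(\rho_\eps,u_\eps,f_\eps)$ of bounded size as $\eps\to0$, with $u_\eps(0)=u_0$, $u_\eps(T)=\ub$ and $f_\eps=0$ outside $\omega$. Along a subsequence, $f_\eps\rightharpoonup f$ in $L^2(0,T;H^{s-1})$ and $\PP u_\eps\to u$ in $C^0([0,T];H^{s-1})$, where $f=0$ outside $\omega$,
\begin{equation}\label{INS}
\partial_tu+u\cdot\nabla u-\mu\Delta u+\nabla\pi=f,\qquad\dv u=0,
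\end{equation}
$u(0)=\PP u_0$ and $u(T)=\ub$.
\end{corollary}

\subsubsection{Arbitrary time, exponentially small error}

The first half of the proof of Theorem~\ref{th:main}(ii) needs no geometric condition. In particular, it applies to $\ub=0$.

\begin{theorem}\label{th:approx}
Let $T>0$ and $\ub\in\R^d$. There are $\delta,C,c>0$ and a compact set $K\subset\omega$ such that, for every $\eps\in(0,1]$ and all data with $\eta:=|\rho_0,u_0|_{s+2,\eps}\le\delta$, some trajectory of size at most $C\eta$, with $\supp f\subset[0,T]\times K$, satisfies
\[
|\rho(T),u(T)|_{s+1,\eps}\le Ce^{-c/\eps^2}\eta .
\]
\end{theorem}

The constant $c$ that we obtain tends to $0$ with $T$. To reach the time $T^*$, we must therefore remove the remaining error at a cost $e^{o(\eps^{-2})}$. This is the main difficulty, and we achieve the cost $\exp(C\eps^{-4/3})$.

For this we use the idea of Beauchard, Koenig and Le Balc'h~\cite{BKL}: above a threshold frequency $N$, the dynamics splits into a hyperbolic and a parabolic part, each with its own control mechanism. In our setting the frequencies below $N$ cost $e^{CN}$, while the hyperbolic eigenvalues above $N$ lie in an interval of length $O(\eps^{-4}N^{-2})$. The choice $N\sim\eps^{-4/3}$ balances these two quantities. In \cite{BKL} the parts are recombined by the Fredholm alternative and a compactness argument, which give no constants. We recombine them by finite differences in time of order comparable to $N$.

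\subsubsection{Large data}

\begin{theorem}\label{th:large}
Let $d\in\{2,3\}$ and $T>T^*$. Let $a_0$ and $u_0$ be smooth, with $\int a_0=0$. There are $\eps_0,C>0$ such that, for every $\eps\le\eps_0$, some trajectory of size at most $C$, with a force supported in $\omega$, goes from $(1+\eps a_0,u_0)$ to $(1,\ub)$ in time $T$.
\end{theorem}

The proof transfers the global controllability of \eqref{INS} to \eqref{NS}. This is possible because the radius $\delta$ in Theorem~\ref{th:main} does not shrink with $\eps$.

We do not treat the time $T=T^*$ or domains with walls, and we do not claim that the loss of two derivatives in Definition~\ref{def} is necessary.

\subsection{Organization of the article}

Section~\ref{sec:prel} contains the spectral analysis and the estimates that are uniform in $\eps$. Theorem~\ref{th:main}(i) is proved in Section~\ref{sec:obst} and Theorem~\ref{th:approx} in Section~\ref{sec:approx}. Section~\ref{sec:exact} proves Theorem~\ref{th:main}(ii) and Corollary~\ref{cor:limit}. Section~\ref{sec:large} proves Theorem~\ref{th:large}.

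\subsection{Bibliographical comments}

\subsubsection{Compressible flows at a fixed Mach number}

Ervedoza, Glass, Guerrero and Puel~\cite{EGGP} prove local exact controllability to constant states with nonzero velocity in dimension one. Ervedoza, Glass and Guerrero~\cite{EGG} treat dimensions two and three, with controls acting on the whole boundary. This is the closest nonlinear result to ours. Later works cover non-constant targets in dimension one~\cite{ES}, heat-conducting fluids~\cite{Mol} and magnetohydrodynamics~\cite{Tao}.

In these works the Mach number is fixed. We know of no earlier exact controllability result that is uniform in it, even for the linearized equations. Theorem~\ref{th:main} gives this uniformity for the nonlinear equations, with a localized force and in optimal time.

\subsubsection{Parabolic-transport systems}

The splitting into hyperbolic and parabolic parts goes back to Lebeau and Zuazua~\cite{LZ}. It is used in~\cite{BKL} to find the minimal control time of linear systems on the circle, including the linearization of \eqref{NS} for $d=1$ and fixed $\eps$. Koenig and Lissy~\cite{KL} extend this to general control matrices, and Olive~\cite{Oli} gives an abstract form of the compactness step. These arguments do not estimate the cost, whereas our problem is entirely about the cost.

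\subsubsection{Controllability in singular limits}

L\'opez, Zhang and Zuazua~\cite{LZZ} obtain null controls for the heat equation as limits of controls for damped wave equations. We borrow their two-stage plan: first make the state exponentially small, then pay for an exact control.

For the penalized Stokes system, uniform estimates are proved in~\cite{IPY,Bad}. That system is purely parabolic and has neither acoustic waves nor a transported density.

For transport with vanishing viscosity~\cite{CG}, the uniform control time is strictly larger than the transport time; its value was recently found by Koike and Laheurte~\cite{KLa}. Theorem~\ref{th:main} shows that no such gap occurs in the low Mach number limit.

\subsubsection{Other tools}

The uniform energy estimates are those of Klainerman and Majda~\cite{KM}, and the passage to the limit follows Lions and Masmoudi~\cite{LM}. We use the Lebeau--Robbiano iteration~\cite{LR}, both in Miller's dual form~\cite{Mil} and in a nonlinear form (see~\cite{Mar} for such iterations). Weights that blow up at the final time come from~\cite{FI96,LTT}, and the Lagrangian formulation is the one in~\cite{Dan}. Removing a part of the spectrum by a filter in time is in the spirit of Haraux~\cite{Har}.

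\section{Preliminary results}\label{sec:prel}

We set
\[
m=s+2,\qquad\gamma=\frac1{\nu\eps^2},\qquad L=\eps^{-4/3},\qquad N=\frac{4L}\nu .
\]
The constants $C,c$ never depend on $\eps$. The symbol $C_\eps$ stands for a quantity of the form $e^{CL}$, with $C$ changing from line to line. It absorbs constants and powers of $1/\eps$.

\subsection{The linearized system and its adjoint}

By Galilean invariance, we may work in the frame that moves with velocity $\ub$. The velocity becomes $v=u-\ub$ and the control region becomes $\omega-t\ub$. Write $\rho=1+\eps a$, $f=\rho h$ and $U=(a,v)$. Then \eqref{NS} reads
\begin{equation}\label{eq:U}
\partial_tU=\A U+(0,h)+\mathcal N(U),\qquad\A(a,v)=(-\eps^{-1}\dv v,\ \LL v-\eps^{-1}\nabla a),
\end{equation}
with
\[
\mathcal N(U)=\Big(-\dv(av),\ -v\cdot\nabla v-\eps^{-1}\big(p'(\rho)/\rho-1\big)\nabla a+(1/\rho-1)\LL v\Big).
\]
Since $H^{s+1}\subset W^{2,\infty}$, we have, when $\|U\|_s$ is small,
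\begin{equation}\label{eq:N}
\|\mathcal N(U)\|_0\le C\|U\|_0\|U\|_{s+1},\qquad\|\mathcal N(U)\|_{s-2}\le C\|U\|_s^2 .
\end{equation}
Let $\HH^k$ be the space of pairs $(a,v)\in H^k$ with $\int a=0$. The operator $\A$ generates a contraction semigroup on each $\HH^k$. The linearized system is
\begin{equation}\label{eq:lin}
\partial_tU=\A U+(0,h).
\end{equation}
If $\Phi(t)=e^{(T-t)\A^*}\Phi_T$ has velocity component $\varphi$, then
\begin{equation}\label{eq:dual}
\langle U(T),\Phi_T\rangle=\langle U(0),\Phi(0)\rangle+\int_0^T\langle h,\varphi\rangle\,dt .
\end{equation}
Changing the sign of the first component turns $\A^*$ into $\A$. It is therefore enough to prove observability estimates for \emph{free solutions} $U(t)=e^{t\A}U(0)$, and we take $U(0)$ to be a trigonometric polynomial.

\subsection{Spectral analysis}

Let $U$ be a free solution. The mean of $v$ is constant. For $n\in\Z^d\setminus\{0\}$, the part of $\hat v(n)$ orthogonal to $n$ decays like $e^{-\mu|n|^2t}$. The remaining coefficients $a_n=\hat a(n)$ and $w_n=-i\,n\cdot\hat v(n)/|n|$ solve
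\begin{equation}\label{eq:block}
\frac d{dt}\begin{pmatrix}a_n\\w_n\end{pmatrix}=M_n\begin{pmatrix}a_n\\w_n\end{pmatrix},\qquad
M_n=\begin{pmatrix}0&|n|/\eps\\-|n|/\eps&-\nu|n|^2\end{pmatrix}.
\end{equation}
Put $\kappa=\nu\eps|n|$. For $\kappa\ge4$, the eigenvalues of $M_n$ are $-\Lambda_n^\h$ and $-\Lambda_n^\p$, where
\[
\Lambda_n^\h=\frac{2\gamma}{1+\sqrt{1-4/\kappa^2}},\qquad\Lambda_n^\p=\nu|n|^2-\Lambda_n^\h .
\]
The eigenvectors are $(1,-\beta_n)$ and $(-\beta_n,1)$ respectively, with $\beta_n=\eps\Lambda_n^\h/|n|$. These formulas give
\begin{equation}\label{eq:eig}
0\le\Lambda_n^\h-\gamma\le\frac{4\gamma}{\kappa^2},\qquad\Lambda_n^\p\ge\frac{\nu|n|^2}2,\qquad0<\beta_n\le\frac2\kappa\le\frac12 .
\end{equation}
In particular, the eigenbasis is well conditioned, uniformly in $n$ and $\eps$. If $|n|>N$, then $\kappa>4\eps^{-1/3}$, so that
\begin{equation}\label{eq:band}
0\le\Lambda_n^\h-\gamma\le N .
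\end{equation}

Let $F^\h$ be the closed span of the modes $(1,-\beta_n)$ with $|n|>N$. Let $F^\p$ be the closed span of all the other modes, \emph{including all the frequencies $|n|\le N$}. Then $\HH^k=F^\h\oplus F^\p$. The two projections are bounded uniformly in $\eps$ and commute with the semigroup. We write $U=U^\h+U^\p$ and $v=v^\h+v^\p$ accordingly.

\begin{prop}\label{prop:diss}
Let $U$ be a free solution containing only frequencies $|n|>R$. For every $k$,
\[
\|U(t)\|_k\le Ce^{-ct\min(R^2,\eps^{-2})}\|U(0)\|_k .
\]
If moreover $U(0)\in F^\p$ and $R\ge N$, then $\|U(t)\|_k\le Ce^{-cR^2t}\|U(0)\|_k$.
\end{prop}

\begin{proof}
Only the block \eqref{eq:block} needs an argument. For $\kappa\ge4$, use \eqref{eq:eig}. For $\kappa\le4$, the quantity $E=|a_n|^2+|w_n|^2+\frac\kappa9\Re(a_n\bar w_n)$ is uniformly equivalent to $|a_n|^2+|w_n|^2$, and
\[
\frac{E'}{\nu|n|^2}=-2|w_n|^2+\tfrac19\big(|w_n|^2-|a_n|^2-\kappa\Re(a_n\bar w_n)\big)\le-|w_n|^2-\tfrac1{18}|a_n|^2.\qedhere
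\]
\end{proof}

\subsection{Observation of finitely many frequencies}

A \emph{cut-off} is a smooth function $\chi:\T^d\to[0,1]$ equal to $1$ on some ball.

\begin{prop}\label{prop:low}
Let $U=(a,v)$ be a free solution and $0<\tau\le1$.
\begin{enumerate}
\item[(i)] For every $k\in\R$, $\|U(\tau)\|_{k-1}\le C\tau^{-3/2}\|v\|_{L^2(0,\tau;H^k)}$.
\item[(ii)] Let $(\chi_t)$ be a continuous family of translates of a cut-off $\chi$, and let $k\ge0$, $R\ge1$. If $U$ contains only frequencies $|n|\le R$, then
\[
\|U(\tau)\|_0\le\tau^{-3/2}e^{CR}\|\chi_tv\|_{L^2(0,\tau;H^{-k})},\qquad C=C(\chi,k).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\theta(t)=t(\tau-t)/\tau^2$. Multiply the second line of \eqref{eq:block} by $\theta^2\bar a_n$, integrate by parts, and use the first line. With norms in $L^2(0,\tau)$, this gives
\[
\|\theta a_n\|^2\le\|w_n\|^2+\eps\Big(\frac2{|n|\tau}+\nu|n|\Big)\|\theta a_n\|\,\|w_n\| .
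\]
Hence $\|\theta a_n\|\le C|n|\tau^{-1}\|w_n\|$. The norm of each Fourier coefficient of $U$ is nonincreasing and $\int_0^\tau\theta^2=\tau/30$, so (i) follows.

For (ii), we use the spectral inequality~\cite{LR,LZ}: for every ball $B$, trigonometric polynomials $\phi$ with frequencies $|n|\le R$ satisfy $\|\phi\|_0\le e^{CR}\|\phi\|_{L^2(B)}$. The constant is invariant under translations of $B$. Thus
\[
\|\phi\|_0^2\le e^{CR}\int\chi_t|\phi|^2\le e^{CR}\|\chi_t\phi\|_{-k}\|\phi\|_k .
\]
Since $\|\phi\|_k\le(2R)^k\|\phi\|_0$, we get $\|\phi\|_1\le e^{CR}\|\chi_t\phi\|_{-k}$. Apply this to $\phi=v(t)$ and use (i).
\end{proof}

\subsection{A stability estimate uniform in $\eps$}

Define $q$ by $\eps q=\int_1^\rho\sqrt{p'(r)}\,dr/r$. Then $\sqrt{p'(\rho)}=1+\eps q\,c_1(\eps q)$ and $1/\rho=1+\eps q\,c_2(\eps q)$, with $c_1,c_2$ smooth near $0$. When $\eps\|q\|_m$ is small, $\|q\|_m$ and $\|a\|_m$ are uniformly equivalent. In either frame, $V=(q,u)$ solves
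\begin{equation}\label{eq:sym}
\partial_tV=\A V-\sum_{j=1}^dB_j(V)\partial_jV+\big(0,\ \eps q\,c_2(\eps q)\LL u+h\big).
\end{equation}
Here $B_j(V)=u_jI+q\,c_1(\eps q)(e_0\otimes e_j+e_j\otimes e_0)$ is symmetric, and $e_0$ is the direction of the component $q$.

For fixed $\eps$, data in $H^m$ and $h\in L^2H^m$, the classical local theory (see~\cite{KM,MN}) gives a unique solution with $V\in C^0H^m$ and $u\in L^2H^{m+1}$. It can be continued as long as $\|V\|_m$ stays bounded and $\eps\|q\|_{L^\infty}$ stays small.

\begin{lemma}\label{lem:stab}
For every $M>0$ there are $\eta_M,C_M>0$ such that the following holds for all $\eps,T\in(0,1]$. Let $h\in L^2(0,T;H^m)$. Let $W\in C^0([0,T];H^{m+2})$ solve \eqref{eq:sym} up to an error term $\mathcal R$, with $\|W(t)\|_{m+2}\le\min(M,\eta_M/\eps)$ for all $t$. If
\[
\eta:=\|V(0)-W(0)\|_m+\|\mathcal R\|_{L^1(0,T;H^m)}\le\eta_M,
\]
then the solution $V$ exists on $[0,T]$ and $\sup_t\|V-W\|_m\le C_M\eta$.
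\end{lemma}

\begin{proof}
Let $Y=V-W$, with velocity component $y$. We argue on an interval where $\|Y\|_m\le\eta_1$, for a small $\eta_1$. Then $\eps\|q\|_m\le\eta_1+\eta_M$, and
\[
\partial_tY=\A Y-\sum_jB_j(V)\partial_jY+\big(0,\eps q\,c_2(\eps q)\LL y\big)+G-\mathcal R .
\]
The term $G$ collects the differences of coefficients multiplied by derivatives of $W$, so $\|G\|_m\le C(M)\|Y\|_m$. Take the scalar product with $Y$ in $H^m$. The singular part of $\A$ is skew-adjoint and disappears. The symmetry of $B_j$ and the usual commutator estimate give
\[
\tfrac12\tfrac d{dt}\|Y\|_m^2+c\|\nabla y\|_m^2\le C(M)\|Y\|_m^2+C\eps\|q\|_m\|\nabla y\|_m\|y\|_{m+1}+\|Y\|_m\|\mathcal R\|_m .
\]
For $\eta_1,\eta_M$ small, the middle term on the right is absorbed, up to $C\|Y\|_m^2$. Gronwall's lemma gives $\|Y\|_m\le C_M\eta$. We decrease $\eta_M$ so that $C_M\eta_M<\eta_1$ and conclude by continuity.
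\end{proof}

The choice $W=0$ shows that, for small data and small $h$ on a time interval of length at most $1$,
\begin{equation}\label{eq:top}
\sup_t\|U(t)\|_m\le C\big(\|U(0)\|_m+\|h\|_{L^1H^m}\big).
\end{equation}

\section{Obstruction to the controllability in small time}\label{sec:obst}

\begin{proof}[Proof of Theorem~\ref{th:main}(i)]
Let $T<T^*$. Suppose that the property in Definition~\ref{def} holds for one value of $\eps$. Some segment $x_0+[0,T]\ub$ avoids $\omega$, so it lies at a positive distance from $K$. In the moving frame, all the controls therefore vanish on $[0,T]\times B$, for some ball $B$ centered at $x_0$.

\step{Step 1: Linearization.}
Choose $a_0\in H^{s+2}$ with zero mean, not smooth in $B$. Let $(U_\alpha,h_\alpha)$ be the controlled solution of \eqref{eq:U} starting from $(\alpha a_0,0)$, for small $\alpha>0$. The pairs $(U_\alpha,h_\alpha)/\alpha$ are bounded in $L^\infty H^s\times L^2H^{s-1}$, and $\mathcal N(U_\alpha)/\alpha\to0$ in $L^\infty H^{s-2}$ by \eqref{eq:N}. A weak limit as $\alpha\to0$ solves \eqref{eq:lin}, with $U(0)=(a_0,0)$, $U(T)=0$ and $h=0$ on $[0,T]\times B$.

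\step{Step 2: The hyperbolic component keeps the singularity.}
For $|n|>N$, the function $z_n=a_n+\beta_nw_n$ solves $z_n'=-\Lambda_n^\h z_n-i\beta_n\,n\cdot\hat h(n)/|n|$. Since $z_n(T)=0$,
\[
\hat a_0(n)=i\int_0^Te^{t\Lambda_n^\h}\beta_n\frac n{|n|}\cdot\hat h(t,n)\,dt .
\]
For large $|n|$, the multiplier in this integral is a classical symbol of order $-1$, uniformly in $t\in[0,T]$. Its convolution kernel on $\T^d$ is thus smooth away from $0$. As $h$ vanishes in $B$, the function $a_0$ is smooth in $B$, a contradiction.
\end{proof}

\section{Control up to an exponentially small error}\label{sec:approx}

\begin{proof}[Proof of Theorem~\ref{th:approx}]
By \eqref{eq:top}, we may begin with a free evolution and assume $T\le1$. Fix a cut-off $\chi$ with compact support $K\subset\omega$.

\step{Step 1: One cycle.}
Let $R\ge1$, $0<\tau\le1/2$, and let $t_0$ be the starting time. Proposition~\ref{prop:low}(ii) with $k=m$, the identity \eqref{eq:dual} and the Riesz theorem give a control $h=\chi(x+t\ub)g$ on $(t_0,t_0+\tau)$ such that
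\[
\|h\|_{L^2H^m}\le\Gamma\|U(t_0)\|_0,\qquad\Gamma=\tau^{-3/2}e^{CR},
\]
and such that the solution of \eqref{eq:lin} starting from $U(t_0)$ has no frequency $|n|\le R$ at time $t_0+\tau$. We apply this control to the nonlinear system, and then take $h=0$ on $(t_0+\tau,t_0+2\tau)$.

Assume that $\|U\|_m$ stays small. By \eqref{eq:N} and interpolation, $\|\mathcal N(U)\|_0\le C\|U\|_0^{1+1/m}\le C\|U\|_0$. Gronwall's lemma bounds $\|U\|_0$ by $C\Gamma\|U(t_0)\|_0$ during the cycle. Duhamel's formula and Proposition~\ref{prop:diss} then give
\begin{equation}\label{eq:cycle}
\|U(t_0+2\tau)\|_0\le C\Gamma e^{-c\tau\min(R^2,\eps^{-2})}\|U(t_0)\|_0+C\big(\Gamma\|U(t_0)\|_0\big)^{1+1/m}.
\end{equation}

\step{Step 2: The parameters.}
Let $b=1+1/(2m)$ and $D=\max(1,1/c)$, with $c$ as in \eqref{eq:cycle}. For $\ell_0\ge1$ to be chosen, set
\[
\ell_j=b^j\ell_0,\qquad R_j=\ell_j^{2/3},\qquad\tau_j=D(\ell_j^{-1/3}+\eps^2\ell_j),\qquad t_j=2\sum_{i<j}\tau_i .
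\]
Then $c\tau_j\min(R_j^2,\eps^{-2})\ge\ell_j$, and the corresponding constants satisfy $\Gamma_j\le\exp(C\ell_j^{2/3})$. Moreover $t_j\le C_*(\ell_0^{-1/3}+\eps^2\ell_j)$, where $C_*$ depends only on $m$ and $D$.

We require $C_*\ell_0^{-1/3}\le T/2$. Let $J$ be the largest integer with $C_*\eps^2\ell_J\le T/2$, or $J=0$ if there is none. In both cases,
\[
t_J\le T,\qquad\ell_J\ge T/(2bC_*\eps^2).
\]

\step{Step 3: Iteration.}
We run the cycles $j=0,\dots,J-1$ and put $h=0$ on $(t_J,T)$. Let $\eta'=e^{\ell_0}\eta$, and take $\delta\le e^{-\ell_0}$. We claim that $\|U(t_j)\|_0\le\eta'e^{-\ell_j}$ for $j\le J$. This holds for $j=0$.

Assume that it holds up to some $j<J$. The control on $(0,t_{j+1})$ then satisfies
\[
\|h\|_{L^2H^m}\le\eta'\sum_{i\ge0}\exp(C\ell_i^{2/3}-\ell_i)\le C\eta .
\]
For $\delta$ small, \eqref{eq:top} shows that $U$ exists on $[0,t_{j+1}]$ with $\|U\|_m\le C\eta$. So \eqref{eq:cycle} applies, and
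\[
\|U(t_{j+1})\|_0\le\eta'\exp(C\ell_j^{2/3})\big(e^{-2\ell_j}+e^{-(1+1/m)\ell_j}\big)\le\eta'e^{-b\ell_j}
\]
if $\ell_0$ is large enough. The choices of $\ell_0$, and then of $\delta$, do not depend on $\eps$. The claim follows.

On $[t_J,T]$, \eqref{eq:top} and Gronwall's lemma give $\|U\|_m\le C\eta$ and $\|U(T)\|_0\le Ce^{-\ell_J}\eta$. By interpolation, $\|U(T)\|_{m-1}\le Ce^{-\ell_J/m}\eta$, which is the required bound.
\end{proof}

\section{Large time exact controllability}\label{sec:exact}

\subsection{Control strategy}

The second stage of the control is provided by the next statement.

\begin{prop}\label{prop:exact}
Let $T>T^*$. There are $C_0>0$ and a compact set $K\subset\omega$ such that, for every $\eps\in(0,1]$ and all data with $\eta:=|\rho_0,u_0|_{s+1,\eps}\le e^{-C_0L}$, some trajectory of size at most $e^{C_0L}\eta$, with $\supp f\subset[0,T]\times K$, reaches $(1,\ub)$ at time $T$.
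\end{prop}

We first show how it implies the theorem.

\begin{proof}[Proof of Theorem~\ref{th:main}(ii)]
Write $T=T_1+T_2$ with $T_1>0$ and $T_2>T^*$. Theorem~\ref{th:approx} on $(0,T_1)$ leads to a state with $|\rho,u|_{s+1,\eps}\le Ce^{-c/\eps^2}\eta$. The function $\exp(C_0\eps^{-4/3}-c\eps^{-2})$ is bounded on $(0,1]$. So, if $\eta$ is below a threshold independent of $\eps$, Proposition~\ref{prop:exact} applies on $(T_1,T)$ and gives a trajectory of size at most $C\eta$.
\end{proof}

To prove Proposition~\ref{prop:exact}, we observe the parabolic component (Section~\ref{sec:par}) and then the hyperbolic component (Section~\ref{sec:hyp}). We deduce the controllability of \eqref{eq:lin} with a source term (Section~\ref{sec:source}) and conclude by a fixed point argument (Section~\ref{sec:fix}).

\subsection{Observation of the parabolic component}\label{sec:par}

\begin{prop}\label{prop:par}
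Let $(\chi_t)$ be a continuous family of translates of a cut-off. Every free solution with values in $F^\p$ satisfies, for $t_0\ge0$ and $0<\tau\le1$,
\[
\|U(t_0+\tau)\|_{1-s}\le e^{C(N+1/\tau)}\|\chi_tv\|_{L^2(t_0,t_0+\tau;H^{1-s})}.
\]
\end{prop}

\begin{proof}
Write $\|\cdot\|$ for $\|\cdot\|_{1-s}$ and $\OO$ for the norm on the right. Put $\Psi(\theta)=N+1/\theta$. Let $[t,t+\theta]\subset[t_0,t_0+\tau]$ and $R\ge\Psi(\theta)$.

On $(t+\theta/2,t+\theta)$, apply Proposition~\ref{prop:low}(ii) to the frequencies $|n|\le R$, and the second part of Proposition~\ref{prop:diss} to the others. This gives
\[
\|U(t+\theta)\|\le e^{C_1R}\big(\OO+e^{-c'R^2\theta}\|U(t)\|\big).
\]
Take $R=D\Psi(\theta)$, with $D\ge1$ such that $c'D^2\ge2C_1D+1$. Since $R^2\theta\ge D^2\Psi(\theta)$ and $\Psi(\theta/2)\le2\Psi(\theta)$, we obtain
\[
e^{-C_1D\Psi(\theta)}\|U(t+\theta)\|\le\OO+\tfrac12e^{-C_1D\Psi(\theta/2)}\|U(t)\| .
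\]
Hence the bounded sequence $x_j=e^{-C_1D\Psi(2^{-j-1}\tau)}\|U(t_0+2^{-j}\tau)\|$ satisfies $x_j\le\OO+x_{j+1}/2$. Therefore $x_0\le2\OO$.
\end{proof}

\subsection{Observation of the hyperbolic component}\label{sec:hyp}

Fix $T>T^*$. Because of the time reversal in \eqref{eq:dual}, we now write $\chi_t(x)=\chi(x+(T-t)\ub)$.

As $T>T^*$, there is $T_0>0$ such that every $x$ satisfies $x+(T-t)\ub\in\omega$ for some $t\in(T_0,T-T_0)$. This relation persists for nearby $x$ and $t$. By compactness, we find a cut-off $\chi\in C_c^\infty(\omega)$, a number $\tau_0\in(0,1]$, a finite smooth partition of unity $(\phi_i)$ on $\T^d$ and times $t_i\in[2\tau_0,T-2\tau_0]$ such that
\begin{equation}\label{eq:geo}
\chi_t=1\text{ on }\supp\phi_i\quad\text{for }|t-t_i|\le\tau_0 .
\end{equation}
We also fix a cut-off $\chi'$ such that $\chi_{t'}=1$ on $\supp\chi'_t$ whenever $|t-t'|\le\tau_0$. Its existence follows from \eqref{eq:geo}.

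For a free solution $U$, set
\[
\tilde U=e^{\gamma t}U=(\tilde a,\tilde v),\qquad Z=\|U^\h(0)\|_{-s},\qquad\OO=\|\chi_t\tilde v\|_{L^2(\tau_0,T;H^{1-s})}.
\]
By \eqref{eq:eig} and \eqref{eq:band}, we have, for $0\le t\le T$,
\begin{equation}\label{eq:hyp}
e^{-NT}Z\le\|\tilde U^\h(t)\|_{-s}\le Z,\qquad\|\tilde v^\h(t)\|_{1-s}\le C\eps^{-1}Z .
\end{equation}

\begin{prop}\label{prop:hyp}
Every free solution satisfies $Z\le C_\eps\OO$.
\end{prop}

\begin{proof}
Let $r\ge1$ be an integer, chosen in Step~3. No constant below depends on $r$. Put $\vartheta=\tau_0/r$ and $\D g(t)=g(t+\vartheta)-g(t)$. Put also $\tau_1=\tau_0/L$, so that
\begin{equation}\label{eq:tau1}
N+1/\tau_1+\gamma\tau_1\le CL .
\end{equation}
Norms without an index are those of $H^{1-s}$.

\step{Step 1: We prove that, for $t\in[2\tau_0,T-\tau_0]$,}
\begin{equation}\label{eq:filter}
\|\D^r\tilde v(t)\|\le E:=C_\eps\big(2^r\OO+(\vartheta N)^rZ\big).
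\end{equation}
On $\tilde v^\h$, the operator $\D$ multiplies the $n$-th Fourier coefficient by $e^{-\vartheta(\Lambda_n^\h-\gamma)}-1$. By \eqref{eq:band}, this factor has modulus at most $\vartheta N$. With \eqref{eq:hyp}, we get
\begin{equation}\label{eq:Dh}
\|\D^r\tilde v^\h(t')\|\le C\eps^{-1}(\vartheta N)^rZ,\qquad0\le t'\le T .
\end{equation}
Next, $\D^r\tilde v(t')$ is a combination of the values $\tilde v(t'+j\vartheta)$, $0\le j\le r$, with coefficients whose moduli add up to $2^r$. Since $\chi'_{t'}=\chi'_{t'}\chi_{t'+j\vartheta}$,
\begin{equation}\label{eq:Dobs}
\|\chi'_{t'}\D^r\tilde v\|_{L^2(t-\tau_1,t;H^{1-s})}\le C2^r\OO .
\end{equation}
Finally, $e^{-\gamma t}\D^r\tilde U^\p$ is a free solution with values in $F^\p$. Proposition~\ref{prop:par} and \eqref{eq:tau1} give
\[
\|\D^r\tilde v^\p(t)\|\le C_\eps\|\chi'_{t'}\D^r\tilde v^\p\|_{L^2(t-\tau_1,t;H^{1-s})}.
\]
On the right, write $\tilde v^\p=\tilde v-\tilde v^\h$ and use \eqref{eq:Dh} and \eqref{eq:Dobs}. Adding \eqref{eq:Dh} once more yields \eqref{eq:filter}.

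\step{Step 2: We prove that, with $I=(T-2\tau_0,T-\tau_0)$,}
\begin{equation}\label{eq:extra}
\|\tilde v\|_{L^2(I;H^{1-s})}\le C^r(\OO+E).
\end{equation}
Fix $i$. For $t\in(t_i,t_i+\vartheta)$, let
\[
y_j(t)=\max_{0\le l<r}\|\phi_i\D^l\tilde v(t+j\vartheta)\| .
\]
We have $\D^l\tilde v(\cdot+\vartheta)=\D^l\tilde v+\D^{l+1}\tilde v$. By \eqref{eq:filter}, it follows that $y_{j+1}\le2y_j+CE$ as long as $t+j\vartheta\le T-\tau_0$. For such $j$,
\[
\|\phi_i\tilde v(t+j\vartheta)\|\le2^j\big(y_0(t)+CE\big),\qquad j\le rT/\tau_0 .
\]
Moreover $y_0(t)\le2^r\sum_{l<r}\|\phi_i\tilde v(t+l\vartheta)\|$. The times $t+l\vartheta$ lie in $(t_i,t_i+\tau_0)$, so \eqref{eq:geo} gives $\|y_0\|_{L^2(t_i,t_i+\vartheta)}\le Cr2^r\OO$.

Since $t_i\le T-2\tau_0$, the points $t+j\vartheta$ cover $I$ up to a finite set. Integrating in $t$, and summing over $j$ and $i$, we obtain \eqref{eq:extra}.

\step{Step 3: Absorption.}
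Apply Proposition~\ref{prop:low}(i), with $k=1-s$, on a subinterval of $I$ of length $\tau_1$, and call $t_*$ its right end. By \eqref{eq:hyp}, \eqref{eq:tau1} and the boundedness of the projection onto $F^\h$,
\[
Z\le Ce^{NT}\|\tilde U(t_*)\|_{-s}\le C_\eps\|\tilde v\|_{L^2(I;H^{1-s})}.
\]
Together with Steps 1 and 2, this gives constants $C_2,C_3$ such that
\[
Z\le e^{C_3L}C_2^r\Big(\OO+\Big(\frac{\tau_0N}r\Big)^rZ\Big).
\]
Let $r$ be the smallest integer larger than both $eC_2\tau_0N$ and $C_3L+1$. The coefficient of $Z$ on the right is then at most $e^{C_3L-r}\le e^{-1}$. Since $r\le CL$, the proposition follows.
\end{proof}

\subsection{Control of the linear system with a source term}\label{sec:source}

Given $\sigma>0$, define the convex increasing functions
\[
\psi_j(t)=\gamma t+\frac{j\sigma}{T-t},\qquad0\le t<T .
\]

\begin{prop}\label{prop:source}
There are $\sigma>0$, independent of $\eps$, and a linear map $(U_0,F)\mapsto g$ with the following property. If $U_0\in\HH^s$ and $e^{\psi_6}F\in L^2H^{s-1}$, the solution $U=(a,v)$ of \eqref{eq:lin} with $U(0)=U_0$ and $h=F+\chi(x+t\ub)g$ satisfies $U(T)=0$ and
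\[
\|e^{\psi_3}U\|_{L^\infty H^s}+\|e^{\psi_3}v\|_{L^2H^{s+1}}+\|e^{\psi_4}g\|_{L^2H^{s-1}}\le C_\eps\big(\|U_0\|_s+\|e^{\psi_6}F\|_{L^2H^{s-1}}\big).
\]
\end{prop}

\begin{proof}
\step{Step 1: Weighted observability.}
Consider a free solution and a time $t\in(0,T]$. Apply Proposition~\ref{prop:par} to $U^\p$ on $(t-\tau,t)$, with $\tau=\min(t/4,1/L)$. Note that $1/\tau\le4/t+L$ and $\gamma\tau\le CL$. Write $\tilde v^\p=\tilde v-\tilde v^\h$, and bound the hyperbolic terms by \eqref{eq:hyp} and Proposition~\ref{prop:hyp}. We get
\[
\|\tilde U(t)\|_{-s}+\|\tilde v(t)\|_{1-s}\le C_\eps e^{C_4/t}\big(\|\chi_{t'}\tilde v\|_{L^2(3t/4,t;H^{1-s})}+\OO\big).
\]
Take $\sigma=3C_4/2$. Then $(6\sigma-C_4)/t\ge4\sigma/t'$ for $t'\ge3t/4$, and so
\[
\|\tilde U(T)\|_{-s}+\|e^{-6\sigma/t}\tilde v\|_{L^2H^{1-s}}\le C_\eps\|e^{-4\sigma/t}\chi_t\tilde v\|_{L^2H^{1-s}}.
\]
Reverse time and divide by $e^{\gamma T}$. In the notation of \eqref{eq:dual}, the result is
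\begin{equation}\label{eq:wobs}
\|\Phi(0)\|_{-s}+\|e^{-\psi_6}\varphi\|_{L^2H^{1-s}}\le C_\eps\|e^{-\psi_4}\chi(x+t\ub)\varphi\|_{L^2H^{1-s}}.
\end{equation}

\step{Step 2: The control.}
By \eqref{eq:wobs}, the linear form
\[
e^{-\psi_4}\chi(x+t\ub)\varphi\longmapsto-\langle U_0,\Phi(0)\rangle-\int_0^T\langle F,\varphi\rangle\,dt
\]
is well defined and bounded on a subspace of $L^2H^{1-s}$. Extend it by continuity to the closure, and by zero on the orthogonal complement. It is then represented by a function $e^{\psi_4}g\in L^2H^{s-1}$, which depends linearly on $(U_0,F)$ and obeys the stated bound. By \eqref{eq:dual}, $U(T)=0$.

\step{Step 3: A scalar estimate.}
Let $\psi=\psi_4$ and $\Lambda\in\mathbb C$. If $z'+\Lambda z=\phi$ and $z(T)=0$, then
\begin{equation}\label{eq:scalar}
\sup_te^{\psi(t)}|z(t)|\le e^{\psi(0)}|z(0)|+\int_0^Te^\psi|\phi| .
\end{equation}
Indeed, fix $t$. By convexity, the inequality $\psi(t)+(t'-t)\Re\Lambda\le\psi(t')$ holds for all $t'\ge t$ if $\psi'(t)\ge\Re\Lambda$, and for all $t'\le t$ otherwise. We use Duhamel's formula from time $T$ in the first case and from time $0$ in the second.

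\step{Step 4: Decay of the state.}
We apply \eqref{eq:scalar} to each Fourier mode of $U$.
\begin{itemize}
\item It applies directly to the mean of $v$ and to the transverse modes.
\item For $0<|n|\le N$, put $M_n$ in triangular form in an orthonormal basis and apply it twice. This costs a factor $C(1+|M_n|)\le C_\eps$.
\item For $|n|>N$, apply it to $z^\h=a_n+\beta_nw_n$ and $z^\p=w_n+\beta_na_n$. Their source terms are bounded by $\beta_n|\hat h(n)|$ and $|\hat h(n)|$. We have $(1-\beta_n^2)a_n=z^\h-\beta_nz^\p$ and $\beta_n\le C/(\eps|n|)$, so $a$ gains one derivative over $h$.
\end{itemize}
Summing over $n$ gives
\[
\|e^{\psi_4}a\|_{L^\infty H^s}+\|e^{\psi_4}v\|_{L^\infty H^{s-1}}\le C_\eps\big(\|U_0\|_s+\|e^{\psi_4}h\|_{L^2H^{s-1}}\big).
\]
Finally,
\[
(\partial_t-\LL)(e^{\psi_3}v)=e^{\psi_3}\big(h-\eps^{-1}\nabla a+\psi_3'v\big),\qquad\psi_3'e^{\psi_3}\le C\eps^{-2}e^{\psi_4}.
\]
The right-hand side of this equation is thus controlled in $L^2H^{s-1}$. The energy estimate for $\partial_t-\LL$ bounds $e^{\psi_3}v$ in $L^\infty H^s\cap L^2H^{s+1}$.
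\end{proof}

\subsection{Control of the nonlinear system}\label{sec:fix}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
We work in the moving frame, with data $(a_0,v_0)$. To avoid the loss of a derivative in the mass equation, we use Lagrangian coordinates. We label the particles by their \emph{final} positions, so that the displacement decays as $t\to T$.

\step{Step 1: Lagrangian formulation.}
Let $\mathcal E$ be the space of vector fields $w$ such that $\|w\|_{\mathcal E}:=\|e^{\psi_3}w\|_{L^2H^{s+1}}$ is finite. For $w\in\mathcal E$, set
\[
\zeta(t)=-\int_t^Tw\,dt',\qquad X(t,y)=y+\zeta(t,y),\qquad J=\det(I+\nabla\zeta).
\]
Since $\psi_3$ increases, $\|e^{\psi_3}\zeta\|_{L^\infty H^{s+1}}\le\sqrt T\|w\|_{\mathcal E}$. In particular, $X(t,\cdot)$ is a diffeomorphism when $\|w\|_{\mathcal E}$ is small. Given a field $h$, define
\begin{equation}\label{eq:euler}
\rho\circ X=1/J,\qquad v\circ X=w,\qquad f\circ X=h/J .
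\end{equation}
The mass equation then holds automatically. Let $S(G)=\mu(G+G^{\mathsf T})+\lambda(\operatorname{tr}G)I$. By Piola's identity, the momentum equation is equivalent to
\[
\partial_tw=\dv\Big[\Big(S\big(\nabla w(I+\nabla\zeta)^{-1}\big)-\eps^{-2}\big(p(1/J)-p(1)\big)I\Big)\cof(I+\nabla\zeta)\Big]+h .
\]
With $b=-\eps^{-1}\dv\zeta$, this takes the form
\begin{equation}\label{eq:lag}
\partial_t(b,w)=\A(b,w)+(0,F[w]+h),\qquad F[w]=\dv\big(Q_1(\nabla\zeta)\nabla w+\eps^{-2}Q_2(\nabla\zeta)\big).
\end{equation}
We also write $J=1+\dv\zeta+Q_3(\nabla\zeta)$. The functions $Q_i$ are smooth near $0$ and independent of $\eps$. At $0$, $Q_1$ vanishes to first order, and $Q_2,Q_3$ vanish to second order.

With $X_0=X(0,\cdot)$, the initial conditions become
\begin{equation}\label{eq:init}
b(0)=(a_0/\rho_0)\circ X_0+\eps^{-1}Q_3(\nabla\zeta(0)),\qquad w(0)=v_0\circ X_0 .
\end{equation}
Let $U_0[w]\in\HH^s$ be the pair of right-hand sides in \eqref{eq:init}, with the mean of the first one removed.

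\step{Step 2: Contraction.}
For $\xi,\xi'$ small in $H^{s+1}$, composition with $\mathrm{id}+\xi$ or with its inverse is bounded on $H^k$ for $0\le k\le s+1$. It is also jointly continuous (see~\cite{IKT}). The mean value formula gives
\[
\|\phi\circ(\mathrm{id}+\xi)-\phi\circ(\mathrm{id}+\xi')\|_s\le C\|\phi\|_{s+1}\|\xi-\xi'\|_s .
\]
Moreover $H^s$ is an algebra and $\psi_6\le2\psi_3$. So, on a ball of $\mathcal E$ whose radius does not depend on $\eps$,
\[
\|U_0[w]\|_s+\|e^{\psi_6}F[w]\|_{L^2H^{s-1}}\le C\eps^{-2}\big(\eta+\|w\|_{\mathcal E}^2\big).
\]
In the same norms, the differences between the values at $w$ and $w'$ are bounded by $C\eps^{-2}(\eta+\|w\|_{\mathcal E}+\|w'\|_{\mathcal E})\|w-w'\|_{\mathcal E}$.

Let $\Theta(w)$ be the velocity given by Proposition~\ref{prop:source} for the data $(U_0[w],F[w])$. For some $C_5$,
\begin{align*}
\|\Theta(w)\|_{\mathcal E}&\le e^{C_5L}\big(\eta+\|w\|_{\mathcal E}^2\big),\\
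\|\Theta(w)-\Theta(w')\|_{\mathcal E}&\le e^{C_5L}\big(\eta+\|w\|_{\mathcal E}+\|w'\|_{\mathcal E}\big)\|w-w'\|_{\mathcal E}.
\end{align*}
If $\eta\le e^{-C_0L}$ with $C_0$ large, then $\Theta$ is a contraction of the closed ball of radius $2e^{C_5L}\eta$. Let $w$ be its fixed point. Let $(b,w)$ and $h=\chi(y+t\ub)g$ be the corresponding state and control.

\step{Step 3: Back to Eulerian coordinates.}
We have $\partial_tb=-\eps^{-1}\dv w$ and $b(T)=0$. Hence $b=-\eps^{-1}\dv\zeta$, and \eqref{eq:lag} holds.

The first condition in \eqref{eq:init} holds up to an additive constant. In other words, $J(0)=1/(\rho_0\circ X_0)+c_0$ for some $c_0\in\R$. Multiply by $\rho_0\circ X_0$ and integrate:
\[
\int\rho_0=|\T^d|+c_0\int\rho_0\circ X_0 .
\]
The mass constraint forces $c_0=0$.

Thus \eqref{eq:euler} defines a trajectory with the prescribed initial data and with $(\rho,v)(T)=(1,0)$. By Proposition~\ref{prop:source} and the composition estimates, its size is at most $C_\eps\eta$. In the fixed frame, $f$ is supported within distance $\|\zeta\|_{L^\infty}\le C_\eps\eta$ of $\supp\chi$. After increasing $C_0$, this support lies in a fixed compact subset of $\omega$.
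\end{proof}

\subsection{The incompressible limit}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
Divide the momentum equation by $\rho_\eps$. The pressure term becomes a gradient, so
\[
\partial_t\PP u_\eps=\PP\big(-u_\eps\cdot\nabla u_\eps+\rho_\eps^{-1}(\LL u_\eps+f_\eps)\big).
\]
This is bounded in $L^2H^{s-2}$, and $u_\eps$ is bounded in $L^\infty H^s$. By Ascoli's theorem, a subsequence of $\PP u_\eps$ converges in $C^0([0,T];H^{s-1})$. We may also assume that $f_\eps$ converges weakly.

We have $\rho_\eps\to1$ in $L^\infty H^s$. The mass equation then gives $\dv u_\eps\to0$ in the sense of distributions, so $z_\eps=(I-\PP)u_\eps\rightharpoonup0$. As $z_\eps$ is a gradient, $\PP(z_\eps\cdot\nabla z_\eps)=\frac12\PP\nabla|z_\eps|^2=0$. Each of the other quadratic terms has a strongly convergent factor, and we can pass to the limit.
\end{proof}

\section{Large data}\label{sec:large}

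We use the global controllability theorem of Coron and Fursikov~\cite{CF} for $d=2$, and of Fursikov and Imanuvilov~\cite{FI99} for $d=3$, in the following form. \emph{For every $T>0$ and every smooth divergence-free initial velocity on $\T^d$, there are a force $f\in L^2((0,T)\times\T^d)$ vanishing outside $\omega$ and a solution $u\in L^2H^2\cap H^1L^2$ of \eqref{INS} with this initial velocity, such that $u(T)=\ub$.}

\begin{proof}[Proof of Theorem~\ref{th:large}]
We work in the fixed frame, with the variables $V=(q,u)$ of \eqref{eq:sym}. Choose $T_0\in(0,1]$ with $T-2T_0>T^*$. Apply Theorem~\ref{th:main} in time $T-2T_0$. It gives $\delta_1>0$, independent of $\eps$, such that every state with the correct mass and with $\|V-(0,\ub)\|_m\le3\delta_1$ can be steered to the target by a trajectory of bounded size. It is enough to reach this ball before time $2T_0$, since the target is a stationary solution.

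\step{Step 1: Following an incompressible flow.}
Apply the theorem above to $\PP u_0$ on $(0,T_0/2)$. Replace the force by a nearby force in $C_c^\infty((0,T_0/2)\times\omega)$, and extend it by zero. Strong solutions are stable under small $L^2$ perturbations of the force, and they are smooth when the data and the force are smooth. A solution close to $\ub$ in $H^1$ at time $T_0/2$ is close to $\ub$ in $H^m$ at time $T_0$, by parabolic smoothing. We thus obtain a smooth solution $(u^\sharp,\pi^\sharp,f^\sharp)$ of \eqref{INS} on $[0,T_0]$, with
\[
u^\sharp(0)=\PP u_0,\qquad\|u^\sharp(T_0)-\ub\|_m\le\delta_1 .
\]
The pair $W=(\eps\pi^\sharp,u^\sharp)$ solves \eqref{eq:sym}, with $h=f^\sharp$, up to an error $O(\eps)$ in $C^0H^m$. By Lemma~\ref{lem:stab}, there is $\delta_2>0$ with the following property. For small $\eps$, the control $h=f^\sharp$ drives every state with
\begin{equation}\label{eq:prepared}
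\|V-(0,\PP u_0)\|_m\le3\delta_2
\end{equation}
into the ball $\|V-(0,\ub)\|_m\le3\delta_1$ in time $T_0$, along a trajectory of bounded size.

\step{Step 2: Removing the acoustic waves in the linear inviscid system.}
Let $\A_0(q,u)=(-\dv u,-\nabla q)$. This operator is skew-adjoint on every $H^k$. Call $\Pi_\alpha$ its eigenprojection for the eigenvalue $i\alpha$; it has finite rank if $\alpha\ne0$. Since $\int a_0=0$, we have $\Pi_0(a_0,u_0)=(0,\PP u_0)$. Choose $R$ so that $Y=\sum_{0<|\alpha|\le R}\Pi_\alpha(a_0,u_0)$ satisfies
\[
\|(a_0,u_0)-(0,\PP u_0)-Y\|_m\le\delta_2 .
\]
Let $B(q,u)=(0,\chi u)$, for a cut-off $\chi\in C_c^\infty(\omega)$. If $\alpha\ne0$, the velocity of an eigenfunction is a nonzero trigonometric polynomial, which cannot vanish on a ball. So $\Pi_\alpha B\Pi_\alpha$ is positive definite on the range of $\Pi_\alpha$. Hence there is a real trigonometric polynomial $\Xi=\sum_{0<|\alpha|\le R}\Pi_\alpha\Xi$ such that $\sum_\alpha\Pi_\alpha B\Pi_\alpha\Xi=-Y$.

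For $0<\tau\le T_0$, define $h$ and $W$ on $(0,\tau)$ by
\[
(0,h)=\tau^{-1}Be^{t\A_0/\eps}\Xi,\qquad\partial_tW=\eps^{-1}\A_0W+(0,h),\qquad W(0)=(a_0,u_0).
\]
Then $\|W(t)\|_{m+2}\le M$, with $M$ independent of $\tau$ and $\eps$. Also $\|h\|_{L^2H^m}\le C\tau^{-1/2}$. For fixed $\tau$, dominated convergence in the eigenfunction expansion gives
\[
\frac1\tau\int_0^\tau e^{-t\A_0/\eps}Be^{t\A_0/\eps}\Xi\,dt\xrightarrow[\eps\to0]{}\sum_\alpha\Pi_\alpha B\Pi_\alpha\Xi=-Y\quad\text{in }H^m .
\]
By Duhamel's formula, $\limsup_{\eps\to0}\|W(\tau)-(0,\PP u_0)\|_m\le\delta_2$.

\step{Step 3: Conclusion.}
For small $\eps$, the function $W$ of Step~2 solves \eqref{eq:sym} up to the viscous and nonlinear terms. Their norm in $L^1(0,\tau;H^m)$ is at most $C(M)\tau$. Moreover $\|V(0)-W(0)\|_m=O(\eps)$.

Fix $\tau$ small, and then take $\eps$ small. Lemma~\ref{lem:stab} shows that the solution $V$ with the control $h$ stays bounded in $H^m$ and satisfies \eqref{eq:prepared} at time $\tau$. We continue with Step~1 and then with Theorem~\ref{th:main}. Mass is conserved throughout, and the sizes of the three pieces are bounded independently of $\eps$.
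\end{proof}

\end{document}
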